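\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\F}{\mathbb F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cI}{\mathcal I}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\rec}{rec}

\title{Polynomially Tight Lower Bounds for Geometric Spanners\\ in $\ell_p$ for $p>4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $p>4$, we determine the exponent in the stretch--size tradeoff for spanners in high-dimensional $\ell_p$, up to a polynomial in the stretch.
For all $n$ and $t\ge2$, we construct $n$ points in $\ell_p$ for which every $t$-spanner has $\Omega(n^{1+1/t^{C}})$ edges, where $C=O(p/(p-4))$.
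The bound places no restriction on the number of hops and allows Steiner vertices.
Since $\widetilde O(n^{1+O_p(1/t^2)})$ edges are known to suffice, the optimal size is $n^{1+1/t^{\Theta_p(1)}}$.
Our pointset encodes walks in a graph of large girth by an algebraic-geometry code.
We also show that linear codes themselves are never hard instances, under any translation-invariant metric.
\end{abstract}

\section{Introduction}

A \emph{$t$-spanner} of a finite set $X\subset\ell_p$ is a weighted graph $G$ on $X$ such that
\[
 \forall x,y\in X,\qquad \|x-y\|_p\le d_G(x,y)\le t\|x-y\|_p .
\]
In a \emph{Steiner} $t$-spanner, $G$ may have further vertices. These are abstract, and the inequalities are required only for the points of $X$, called \emph{terminals}.
A spanner is \emph{$h$-hop} if the upper bound is always witnessed by a path of at most $h$ edges.

For general $n$-point metrics, the optimal size of a $t$-spanner is $n^{1+\Theta(1/t)}$. The greedy algorithm attains it~\cite{ADDJS93}, and graphs of large girth give the lower bound.
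Geometry helps even in high dimension.
Har-Peled, Indyk and Sidiropoulos~\cite{HIS13} used locality-sensitive hashing to obtain Euclidean spanners with $\widetilde O(n^{1+O(1/t^2)})$ edges, and the size $\widetilde O(n^{1+O_p(1/t^2)})$ is now known for every fixed $p>2$~\cite{KP25,KPS25}.

These bounds are optimal for $2$-hop spanners~\cite{HIS13}.
Krauthgamer and Petruschka~\cite{KP26} gave a short proof of this fact and extended it to Steiner spanners.
They also showed that the hard instance, the Hamming cube, has a $3$-hop $O(1)$-spanner of near-linear size.
They ask whether constant stretch can always be achieved with $n^{1+o(1)}$ edges in Euclidean space, and point out that among the $\ell_p$ spaces the answer is known only for $p=\infty$.
We study the quantitative form of this problem. Let $\rho_p(t)$ be the infimum of all $\rho$ such that every $n$-point subset of $\ell_p$ has a $t$-spanner with $O(n^{1+\rho})$ edges.

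\begin{question}\label{que:main}
For $p<\infty$, does $\rho_p(t)$ decay only polynomially in $t$, as it does for $2$-hop spanners, or can additional hops give a superpolynomial improvement?
\end{question}

\subsection{Our Results}

Our main result, proved in Sections~\ref{sec:lb} and~\ref{sec:decode}, answers Question~\ref{que:main} for every $p>4$.

\begin{theorem}\label{thm:main}
Let $4<p<\infty$. There is $C=O(p/(p-4))$ such that, for all $t\ge2$ and $n\ge2$, some $n$-point subset of $\ell_p$ requires at least
$\frac14\, n^{1+1/t^{C}}$
edges in every $t$-spanner, even if Steiner vertices are allowed.
\end{theorem}

Together with~\cite{KPS25}, this gives
\[
 t^{-C}\le\rho_p(t)\le O_p(t^{-2})\qquad\text{for all }p>4\text{ and }t\ge2.
\]
In particular, constant stretch and $n^{1+o(1)}$ edges cannot be achieved together in these spaces.
The theorem is uniform in $n$ and $t$, so it covers the whole range from constant stretch to stretch $(\log n)^{\Omega(1)}$.
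In this range, it shows that the known $2$-hop constructions are optimal among all spanners, up to a polynomial change in the stretch.

The result falls short of a complete answer in two ways.
It does not determine the power of $t$, and we have not tried to optimize $C$.
It also says nothing about $p\le4$, which includes the Euclidean case; Remark~\ref{rem:four} explains where the threshold comes from.

Our hard instance is a nonlinear set of binary strings under a translation-invariant metric.
Our second result, proved in Appendix~\ref{app:linear}, shows that nonlinearity is necessary.
At the price of three more hops, it extends the spanner of~\cite{KP26} for the Hamming cube to all linear codes.

\begin{theorem}\label{thm:linear}
Let $X$ be a vector space over $\F_2$ with $n\ge2$ elements, equipped with a translation-invariant metric of aspect ratio $\Phi$.
Then $X$ has a $6$-hop $O(1)$-spanner with $O(n(1+\log\Phi))$ edges.
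\end{theorem}

\subsection{Related Work}

Upper bounds for high-dimensional spanners also appear in~\cite{FN22}, and fast constructions from nearest-neighbor search in~\cite{APSZ26}.
Nearly quadratic lower bounds are known for small stretch, for example below $\sqrt2$ when Steiner vertices must lie in Euclidean space~\cite{AZ23}.

Our proof borrows several ideas.
Arzhantseva, Guentner and \v Spakula~\cite{AGS12} and Ostrovskii~\cite{Ost12} embed graphs of large girth by representing a walk by the set of edges it uses an odd number of times. The resulting pointsets are exponentially larger than the base graph, so they do not give polynomial lower bounds.
Shrinking a hypercube by means of low-degree polynomials is the idea behind the short code~\cite{BGHMRS15}.
Obtaining large girth from matrix groups goes back to Margulis~\cite{Mar82}.
We use the curves of Garcia and Stichtenoth~\cite{GS96} in place of Reed--Solomon codes to keep the alphabet size independent of $n$, much as in~\cite{Rub18}.
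Finally, Section~\ref{sec:decode} adapts Prony's method, in the moment-matrix form of Curto and Fialkow~\cite{CF96}.

\section{Preliminaries}

\paragraph{Mixed norms.}
Let $\Omega$ and $\Sigma$ be finite sets. For a tuple $z=(z_s)_{s\in\Omega}$ of subsets of $\Sigma$, put
\begin{equation}\label{eq:norm}
 \|z\|=\Big(\frac1{|\Omega|}\sum_{s\in\Omega}|z_s|^{p/2}\Big)^{1/p},
\end{equation}
and let $\oplus$ denote coordinatewise symmetric difference.
Then $\|x\oplus y\|$ is the distance between the indicator vectors of $x$ and $y$ in $L_p(\Omega;\ell_2^\Sigma)$.
This metric embeds isometrically into $\ell_p$, because $\ell_2$ embeds isometrically into $L_p$ and every finite subset of $L_p$ embeds isometrically into $\ell_p$~\cite{Ball90}.

\paragraph{Interpolation.}
Any one of $r$ distinct points can be separated from the others by a product of $r-1$ affine functions. This gives the following, over every field and in every dimension.

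\begin{fact}\label{fact:interp}
Every function on a set of $r$ points agrees with a polynomial of degree less than $r$.
Hence, if finitely many weights $c_y$ satisfy $\sum_y c_yf(y)=0$ for all monomials $f$ of degree at most $k$, then either all the weights are zero or more than $k$ of them are nonzero.
\end{fact}

\paragraph{Function fields.}
We need one existence theorem; see~\cite{Sti09} for background.

\begin{theorem}[\cite{GS96}]\label{thm:gs}
Let $q$ be a power of $4$, and let $\gamma=q^{j/2}$ for an integer $j\ge1$.
There is a function field $F$ over $\F_q$ of genus at most $\gamma$ with distinct rational places $P_\infty,P_1,\dots,P_N$, where $N=(\sqrt q-1)\gamma$.
\end{theorem}

Let $\cL(h)$ be the $\F_q$-space of elements of $F$ whose only pole is at $P_\infty$ and has order at most $h$. We use three standard properties:
\begin{itemize}
\item $\cL(h)\cL(h')\subseteq\cL(h+h')$;
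\item a nonzero element of $\cL(h)$ vanishes at no more than $h$ of the places $P_i$;
\item $|\cL(2\gamma)|\ge q^\gamma$, by the Riemann--Roch theorem.
\end{itemize}

\paragraph{Valuations.}
Let $T$ be an indeterminate, let $K=F(T)$, and let $\overline F\subset\overline K$ be algebraic closures.
A \emph{finite valuation} is an extension to $\overline K$ of the order of vanishing at an irreducible polynomial in $F[T]$.
An \emph{infinite valuation} is an extension of $-\deg_T$.
We use the following standard facts.
\begin{enumerate}
\item[(V1)] The elements whose finite valuations are all nonnegative form a ring $\cI$, the integral closure of $F[T]$.
\item[(V2)] An element whose valuations are all nonnegative lies in $\overline F$. Every valuation of a nonzero element of $\overline F$ is zero.
\item[(V3)] An element of degree at most $g$ over $K$ has no valuation in the open interval $(-1/g,0)$.
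\end{enumerate}

\section{Spanner Lower Bound}\label{sec:lb}

Fix $p>4$ and $t\ge2$, and set
\[
 g=\lceil72t^2\rceil,\qquad m=5g,\qquad k_0=100g^4,\qquad k_1=\big\lceil g^{8p/(p-4)}\big\rceil .
\]
Let $q$ be the power of $4$ with $50gk_1\le\sqrt q<100gk_1$.
Note that $g\ge288$ and $q\le t^{O(p/(p-4))}$.
The heart of the proof is the following pointset, which locally resembles a tree of large degree.

\begin{lemma}\label{lem:instance}
For every $\gamma=q^{j/2}$ with $j\ge1$, there are a nonempty set $X\subset\ell_p$ of size at most $2^{\gamma q^{10}}$, a (possibly infinite) graph $\Gamma$ of girth at least $5g$, and a map $\pi:X\to V(\Gamma)$, such that every $x\in X$ satisfies the following.
\begin{enumerate}
\item[(a)] There are $q^\gamma$ points $y\in X$ with $\|x-y\|_p\le\sqrt2$ whose images $\pi(y)$ are distinct neighbors of $\pi(x)$.
\item[(b)] Every $y\in X$ with $\|x-y\|_p\le6t$ has $d_\Gamma(\pi(x),\pi(y))\le g$.
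\item[(c)] At most $q^{\gamma/4}$ points $y\in X$ have both $\|x-y\|_p\le6t$ and $\pi(y)=\pi(x)$.
\end{enumerate}
\end{lemma}

We first derive the theorem from the lemma by a charging argument.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We prove the bound $\frac14n^{1+1/q^{11}}$, which suffices because $q^{11}\le t^{O(p/(p-4))}$.
If $\log_2n<q^{11}$, this is less than $n/2$ and follows from connectivity.
Otherwise, take the largest $\gamma=q^{j/2}$ with $\gamma q^{10}\le\log_2n$. Then $j\ge1$ and $2^\gamma\ge n^{1/q^{11}}$.
Let $X$ be the set from Lemma~\ref{lem:instance}.
Our instance consists of $\lfloor n/|X|\rfloor$ translates of $X$ and enough additional single points to reach size $n$, with all these parts more than $3t$ apart.
The translates contain at least $n/2$ points.
For each such point $x$, fix $q^\gamma$ points $y$ in its translate as in (a), and call the ordered pairs $(x,y)$ \emph{short}.

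Let $G$ be a Steiner $t$-spanner. For each vertex $z$ of $G$, fix a terminal $\hat z$ closest to $z$ in $G$.
Consider a short pair $(x,y)$ and a shortest path $x=z_0,\dots,z_h=y$ in $G$.
This path has length at most $\sqrt2\,t$, and therefore
\begin{equation}\label{eq:near}
 \|\hat z_i-x\|_p\le d_G(\hat z_i,z_i)+d_G(z_i,x)\le2d_G(z_i,x)\le3t .
\end{equation}
In particular, all the $\hat z_i$ lie in the translate that contains $x$.
By (b), each $\pi(\hat z_i)$ is within distance $g$ of both $\pi(x)$ and $\pi(\hat z_{i+1})$.
Join $\pi(\hat z_i)$ to $\pi(\hat z_{i+1})$ by the shortest path in $\Gamma$, which is unique by the girth bound.
These paths form a walk from $\pi(x)$ to $\pi(y)$ inside the ball of radius $2g$ around $\pi(x)$.
The ball induces a tree, because $5g>4g+1$, so the walk uses the edge $\{\pi(x),\pi(y)\}$.
Charge $(x,y)$ to an edge $\{z_i,z_{i+1}\}$ of $G$ whose path contains this edge of $\Gamma$.

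Now fix an edge $\{z,z'\}$ of $G$ and count the pairs charged to it.
They all lie in the translate that contains $\hat z$.
The path between $\pi(\hat z)$ and $\pi(\hat z')$ has at most $g$ edges, leaving at most $2g$ options for $(\pi(x),\pi(y))$.
By~\eqref{eq:near}, any two candidates for $x$ are within distance $6t$, so by (c) there are at most $q^{\gamma/4}$ of them for each option.
Finally, $x$ and $\pi(y)$ determine $y$. Hence
\[
 |E(G)|\ge\frac n2\cdot\frac{q^\gamma}{2g\,q^{\gamma/4}}\ge\frac n2\cdot 2^\gamma\ge\frac12\,n^{1+1/q^{11}}. \qedhere
\]
\end{proof}

We now describe the idea behind Lemma~\ref{lem:instance}.
Recording the parity with which a walk uses each edge of a base graph, as in~\cite{AGS12,Ost12}, would give (a)--(c) with far too many points.
We instead describe every edge by nine polynomials, and evaluate them at $O_{p,t}(\gamma)$ \emph{sites}.
At each site, the edge becomes a symbol from an alphabet whose size does not depend on $\gamma$, and we record only the parities of these symbols.

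The danger is that a long walk may have a sparse record, because its symbols cancel.
To control this, we use the \emph{moments} of the walk, that is, the sums of low-degree monomials over its edges.
The moments are polynomials themselves, so an identity among them that holds at half of the sites holds everywhere.
We deduce that a walk with a sparse record has the same moments as a short path, which gives (b).
For a closed walk, this path is empty, and so the record at each site is either empty or very large.
The norm~\eqref{eq:norm} penalizes such concentration, which gives (c).

\subsection{The Construction}

Let $F$ be given by Theorem~\ref{thm:gs}. All fields below have characteristic $2$.

\paragraph{Sites.}
Let $R_i$ be the set of polynomials in $T$ of degree at most $i$ with coefficients in $\cL(4i\gamma)$.
Then $R_iR_j\subseteq R_{i+j}$, and $R=\bigcup_iR_i$ is a subring of $F[T]$.
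Fix $\Lambda\subset\F_q$ with $|\Lambda|=16000g^6$, and note that $|\Lambda|\le g^8\le k_1\le\sqrt q$.
The set of sites is
\[
 \Omega=\{P_1,\dots,P_N\}\times\Lambda,\qquad\text{so that }|\Omega|\le q\gamma .
\]
Evaluation at a site $s=(P,\lambda)$, which substitutes $T=\lambda$ and then evaluates at $P$, is a ring homomorphism $R\to\F_q$.

\begin{claim}\label{clm:zeros}
A nonzero element of $R_{4000g^6}$ vanishes at fewer than half of the sites.
\end{claim}

\begin{proof}
The substitution $T=\lambda$ gives zero for at most $4000g^6=|\Lambda|/4$ values of $\lambda$.
For every other $\lambda$, it gives a nonzero element of $\cL(16000g^6\gamma)$, which vanishes at no more than $|\Lambda|\gamma<N/4$ places.
\end{proof}

\paragraph{The graph $\Gamma$.}
Call an element of $\cI$ \emph{reduced} if all its infinite valuations exceed $-m$.
For example, every polynomial in $\overline F[T]$ of degree less than $m$ is reduced.
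If two reduced elements are congruent modulo $T^m\cI$, then they are equal. Indeed, their difference divided by $T^m$ lies in $\cI$ and has positive infinite valuations, so it is zero by (V2).

For $a\in\overline F$, define
\[
 E_a=\begin{pmatrix}a\\1\end{pmatrix}\begin{pmatrix}1&a\end{pmatrix}=\begin{pmatrix}a&a^2\\1&a\end{pmatrix},
 \qquad \sigma_a=I+TE_a .
\]
Since $E_a^2=0$, we have $\sigma_a^2=I$.
The vertices of $\Gamma$ are the $2\times2$ matrices with reduced entries that are congruent to $I$ modulo $T\cI$.
Vertices $u$ and $v$ are joined by an edge labeled $a\in\overline F$ if
\[
 v\equiv u\sigma_a\pmod{T^m\cI}.
\]
This relation is symmetric, and each vertex has at most one edge with any given label.
A \emph{dart} is a triple $(u,v,a)$ that describes an oriented edge. We view it as a point of $\overline K^9$.

\begin{claim}\label{clm:girth}
The graph $\Gamma$ is simple and has girth at least $m$.
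\end{claim}

\begin{proof}
Otherwise, there is a closed walk from some vertex $u$ with labels $a_1,\dots,a_r$, where $1\le r<m$ and consecutive labels differ.
Since $u\equiv I$ modulo $T\cI$, it is invertible modulo $T^m\cI$. Thus $\sigma_{a_1}\cdots\sigma_{a_r}\equiv I$ modulo $T^m\cI$.
Both sides have reduced entries, so they are equal.
However, the coefficient of $T^r$ on the left is
\[
 E_{a_1}\cdots E_{a_r}=\prod_{i<r}(a_i+a_{i+1})\cdot\begin{pmatrix}a_1\\1\end{pmatrix}\begin{pmatrix}1&a_r\end{pmatrix}\ne0. \qedhere
\]
\end{proof}

\paragraph{The base graph.}
Let $B$ be the following finite subgraph of $\Gamma$.
Its vertices are the matrices $u=I+\sum_{i=1}^{m-1}u_iT^i$ in which $u_i$ has entries in $\cL(4i\gamma)$, and its edges are those with labels in $\cL(2\gamma)$.
For such a label $a$, the matrix $E_a$ has entries in $\cL(4\gamma)$. Hence deleting the $T^m$ term from $u\sigma_a$ gives a vertex of $B$ again.
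Thus every vertex of $B$ has at least $q^\gamma$ neighbors in $B$, and every dart of $B$ lies in $R_m^9$.

\paragraph{Records and moments.}
Let $\mu\subset R_m^9$ be finite.
Its \emph{record} is the tuple $z=(z_s)_{s\in\Omega}$, where $z_s\subseteq\F_q^9$ consists of the points that are the evaluation at $s$ of an odd number of elements of $\mu$.
Its \emph{moments} are given by the $K$-linear functional
\[
 S(f)=\sum_{e\in\mu}f(e),\qquad f\in K[Y_1,\dots,Y_9].
\]
If $f$ has coefficients in $\F_q$ and degree at most $k$, then
\begin{equation}\label{eq:eval}
 S(f)\in R_{km},\qquad\text{and}\qquad S(f)(s)=\sum_{y\in z_s}f(y)\quad\text{for every site }s.
\end{equation}

For a walk $W$ in $B$, take $\mu$ to consist of both darts of every edge that $W$ uses an odd number of times, and denote its record by $\rec(W)$.
Concatenating walks combines their records by $\oplus$, and reversing a walk leaves its record unchanged.
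If $W$ goes from $u_0$ to $v_0$ and $f$ depends only on the first matrix of a dart, then the sum telescopes:
\begin{equation}\label{eq:boundary}
 S(f)=f(u_0)+f(v_0).
\end{equation}

\paragraph{The pointset.}
Let $X$ be the set of records of all walks in $B$ that start at $I$, with the distance $\|x\oplus y\|$ from~\eqref{eq:norm}.
Then $X$ is isometric to a subset of $\ell_p$, and $|X|\le2^{|\Omega|q^9}\le2^{\gamma q^{10}}$.
Let $\pi(x)$ be the endpoint of a walk from $I$ with record $x$.
This is well defined: by~\eqref{eq:eval} and~\eqref{eq:boundary}, the record determines the entries of the endpoint at all sites, and by Claim~\ref{clm:zeros} these determine the endpoint.
For all $x,y\in X$, the tuple $x\oplus y$ is the record of a walk from $\pi(x)$ to $\pi(y)$.

\subsection{The Analysis}

The following lemma is proved in Section~\ref{sec:decode}.
It replaces a set with a sparse record by a small set that has the same moments and obeys the same bounds on valuations.

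\begin{lemma}\label{lem:decode}
Let $\mu\subset R_m^9$ be finite, and suppose that its record $z$ has $|z_s|\le g$ for at least half of the sites.
Then there are a set $\nu\subset\overline K^9$ with $|\nu|\le g$ and nonzero weights $c_y\in\overline K$ for $y\in\nu$, such that:
\begin{enumerate}
\item[(i)] $S(f)=\sum_{y\in\nu}c_yf(y)$ for every $f\in K[Y_1,\dots,Y_9]$ of degree at most $k_0$.
\item[(ii)] Let $\val$ be a valuation and let $\phi\in K[Y_1,\dots,Y_9]$ have degree at most $3$. If $\val(\phi(e))\ge0$ for all $e\in\mu$, then $\val(\phi(y))\ge0$ for all $y\in\nu$.
\end{enumerate}
\end{lemma}

We apply it to walks.

\begin{claim}\label{clm:path}
Let $W$ be a walk in $B$ from $u_0$ to $v_0$ with $\|\rec(W)\|\le6t$. Then $d_\Gamma(u_0,v_0)\le g$.
Moreover, if $u_0=v_0$, then $S(f)=0$ for every $f$ of degree at most $k_0$.
\end{claim}

\begin{proof}
Let $z=\rec(W)$. Since $(6t)^2\le g/2$, Markov's inequality shows that $|z_s|>g$ for at most a $2^{-p/2}\le1/4$ fraction of the sites.
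Let $\nu$ and $(c_y)$ be given by Lemma~\ref{lem:decode}.

We first check that every point $(u,v,a)\in\nu$ is a dart of $\Gamma$.
Apply (ii) to the following polynomials in the nine coordinates. Each has degree at most $3$ and satisfies the hypothesis on all darts of $B$.
\begin{itemize}
\item The coordinate $a$, with every valuation. By (V2), this gives $a\in\overline F$.
\item The entries of $(u+I)/T$ and $(v+I)/T$ with every finite valuation, and the entries of $u/T^{m-1}$ and $v/T^{m-1}$ with every infinite valuation. By (V1), $u$ and $v$ are vertices of $\Gamma$.
\item The entries of $(v+u\sigma_a)/T^m$, with every finite valuation. By (V1), $v\equiv u\sigma_a$ modulo $T^m\cI$.
\end{itemize}

Next, $\mu$ is invariant under reversing darts. So by (i), the weighted set $\nu$ and its reversal have the same moments up to degree $k_0\ge2g$, and by Fact~\ref{fact:interp} they coincide.
Thus $\nu$ is the set of darts of a subgraph of $\Gamma$ with at most $g/2$ edges. This subgraph is a forest by Claim~\ref{clm:girth}.

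By (i), \eqref{eq:boundary} and Fact~\ref{fact:interp}, the total weight of the darts of $\nu$ that leave a vertex $u$ is $\mathbf 1[u=u_0]+\mathbf 1[u=v_0]$, computed in characteristic $2$.
At a leaf of the forest, this total is a single nonzero weight.
If $u_0=v_0$, the forest therefore has no leaves. Then $\nu$ is empty, and (i) gives $S(f)=0$.
If $u_0\ne v_0$, the forest contains an edge at $u_0$, and its only possible leaves are $u_0$ and $v_0$. It is then a path between them.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:instance}]
We have already bounded $|X|$ and the girth of $\Gamma$.
Extending a walk by one edge changes its record in at most two points per site, so it moves the corresponding point of $X$ by at most $\sqrt2$. This proves (a).
Part (b) is the first assertion of Claim~\ref{clm:path}.

For (c), it suffices to count the records $z$ of closed walks with $\|z\|\le6t$. Fix such a record.
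By Claim~\ref{clm:path} and~\eqref{eq:eval}, every monomial of degree at most $k_0$ sums to zero over every $z_s$.
By Fact~\ref{fact:interp}, each $z_s$ is either empty or has more than $k_0$ points.
The fraction of sites with $z_s\ne\emptyset$ is therefore at most
\[
 \Big(\frac{(6t)^2}{k_0}\Big)^{p/2}\le\Big(\frac1{200g^3}\Big)^2<\frac1{2|\Lambda|}.
\]
Consequently, for \emph{every} $\lambda\in\Lambda$, the set $z_{(P_i,\lambda)}$ is empty for at least $N/2$ places $P_i$.

This lets us raise the degree from $k_0$ to $k_1$.
Let $f$ be a monomial of degree at most $k_1$, and let $\lambda\in\Lambda$.
By~\eqref{eq:eval}, substituting $T=\lambda$ into $S(f)$ gives an element of $\cL(4k_1m\gamma)=\cL(20gk_1\gamma)$.
This element vanishes at $N/2>20gk_1\gamma$ or more places, so it is zero.
Thus $f$ sums to zero over every $z_s$, and every nonempty $z_s$ has more than $k_1$ points. It follows that
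\begin{align*}
 \sum_s|z_s|
 &\le k_1^{1-p/2}\sum_s|z_s|^{p/2}
 \le k_1^{1-p/2}g^{p/2}|\Omega|
 &&\text{since $\|z\|^2\le g$,}\\
 &\le100\,g^{p/2+9}\,k_1^{2-p/2}\,\gamma
 &&\text{since $|\Omega|\le100gk_1\gamma\cdot g^8$,}\\
 &\le\gamma/100
 &&\text{since $k_1^{p/2-2}\ge g^{4p}$ and $p>4$.}
\end{align*}
So $z$ is a subset of $\Omega\times\F_q^9$ with at most $\gamma/100$ elements, and this ground set has size at most $\gamma q^{10}$.
The number of such subsets is at most $(100e\,q^{10})^{\gamma/100}\le q^{\gamma/4}$.
\end{proof}

\begin{remark}\label{rem:four}
The threshold $p>4$ comes from the last display.
Forcing the nonempty sets $z_s$ to have more than $k_1$ points gains a factor $k_1^{p/2-1}$.
Controlling moments of degree $k_1$ costs a factor $k_1$ in the number of sites.
The gain exceeds the cost exactly when $p>4$.
\end{remark}

\section{From Sparse Records to Sparse Sets}\label{sec:decode}

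This section proves Lemma~\ref{lem:decode}.
The moments of a set of $g$ points form a matrix of rank at most $g$, and the points can be recovered as the joint eigenvalues of certain commuting matrices.
The rank bound holds at half of the sites, so it holds over $K$, and we carry out the recovery there.
For (ii), we observe that a pole of $\phi(y)$ would be amplified in a high power of $\phi$ beyond what the moments allow.

\begin{proof}[Proof of Lemma~\ref{lem:decode}]
Call a site $s$ \emph{light} if $|z_s|\le g$.
Let $M$ be the matrix whose rows and columns are indexed by the monomials of degree at most $2k_0$, with entries $M_{f,f'}=S(ff')$.
By~\eqref{eq:eval}, every minor of $M$ of order at most $g+1$ lies in $R_{8gk_0m}=R_{4000g^6}$, so Claim~\ref{clm:zeros} applies to it.

\medskip\noindent\emph{The rank.}
By~\eqref{eq:eval}, $M(s)=Q_sQ_s^{\top}$, where $Q_s$ is the matrix of values of the monomials at the points of $z_s$.
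If $s$ is light, then $Q_s$ has full column rank by Fact~\ref{fact:interp}, so $M(s)$ has rank $|z_s|\le g$.
Every minor of order $g+1$ thus vanishes at half of the sites or more, and hence is zero.
So the rank $r$ of $M$ over $K$ is at most $g$.
If $r=0$, take $\nu=\emptyset$.

Otherwise, fix a nonzero minor of order $r$, and a light site $s$ at which it does not vanish. Then $|z_s|=r$.
By Fact~\ref{fact:interp}, there are monomials $b_1=1,b_2,\dots,b_r$ of degree less than $g$ whose $r\times r$ matrix $Q$ of values on $z_s$ is invertible.
For a polynomial $f$, define
\[
 H_f=\big(S(b_ifb_j)\big)_{i,j\le r},\qquad H=H_1 .
\]
Since $H(s)=QQ^\top$ is invertible, $H$ is invertible over $K$. Put $A_f=H^{-1}H_f$.

\medskip\noindent\emph{The points.}
The matrix $M$ has rank $r$, and $H$ is an invertible $r\times r$ submatrix of it. Hence $M=M_{*,b}H^{-1}M_{b,*}$, where $M_{*,b}$ and $M_{b,*}$ consist of the columns and rows indexed by $b_1,\dots,b_r$.
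Let $f$ and $f'$ have degree at most $k_0$. Then $b_if$ and $f'b_j$ have degree at most $2k_0$, so by bilinearity $H_{ff'}=H_fH^{-1}H_{f'}$. Equivalently, $A_{ff'}=A_fA_{f'}$.
Therefore $A_{Y_1},\dots,A_{Y_9}$ commute, and
\begin{equation}\label{eq:hom}
 A_f=f(A_{Y_1},\dots,A_{Y_9})\qquad\text{whenever }\deg f\le k_0 .
\end{equation}

Since $q\ge g$, there is a polynomial $\theta$ over $\F_q$ of degree less than $g$ that is injective on $z_s$.
The entries of $A_\theta$ lie in $R[1/\det H]$, so they can be evaluated at $s$, which gives
\[
 A_\theta(s)=(Q^\top)^{-1}\operatorname{diag}\big(\theta(y)\big)_{y\in z_s}\,Q^\top .
\]
This matrix has distinct eigenvalues. The discriminant of the characteristic polynomial of $A_\theta$ is thus nonzero, and $A_\theta$ has $r$ distinct eigenvalues in $\overline K$.
Each $A_{Y_i}$ commutes with $A_\theta$, so it is diagonal in the eigenbasis of $A_\theta$.

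Let $y_1,\dots,y_r\in\overline K^9$ be the joint eigenvalues of $A_{Y_1},\dots,A_{Y_9}$.
By~\eqref{eq:hom}, if $\deg f\le k_0$, then in this basis $A_f$ is diagonal with entries $f(y_1),\dots,f(y_r)$.
The points $y_i$ are distinct, because $\theta$ separates them.
Since $b_1=1$, we have $S(f)=(HA_f)_{1,1}$, which is a linear combination of $f(y_1),\dots,f(y_r)$ with coefficients independent of $f$.
Let $\nu$ consist of the points with nonzero coefficients. This proves (i).

\medskip\noindent\emph{The valuations.}
Let $\val$ and $\phi$ be as in (ii), and let $j=10g^4+1$.
Since $3j\le k_0$, equation~\eqref{eq:hom} gives
\[
 A_\phi^{\,j}=\frac{1}{\det H}\operatorname{adj}(H)\,H_{\phi^j}.
\]
For every $e\in\mu$, each product $b_i(e)b_{i'}(e)$ is a polynomial in $T$ of degree at most $2gm$, and $\val(\phi(e)^j)\ge0$.
In particular, $\det H$ is a nonzero polynomial in $T$ of degree at most $2g^2m=10g^3$.
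We bound the three factors, in the order displayed.
\begin{itemize}
\item If $\val$ is finite, their entries have valuations at least $-10g^3$, $0$ and $0$.
\item If $\val$ is infinite, their entries have valuations at least $0$, $-2gm(g-1)$ and $-2gm$.
\end{itemize}
In both cases, all entries of $A_\phi^{\,j}$ have valuation at least $-10g^3$, and hence so do its eigenvalues.
For $y\in\nu$, this gives
\[
 \val(\phi(y))\ge-\frac{10g^3}{j}>-\frac1g .
\]
But $\phi(y)$ is an eigenvalue of the $r\times r$ matrix $A_\phi$, whose entries lie in $K$, so it has degree at most $g$ over $K$.
By (V3), $\val(\phi(y))\ge0$, which proves (ii).
\end{proof}

\appendix
\section{Near-Linear Spanners for Linear Codes}\label{app:linear}

This appendix proves Theorem~\ref{thm:linear}.
As in~\cite{KP26}, we route through a covering code. If balls grow slowly, one covering code suffices. Otherwise, we split each move into two parts and use a separate code for each.

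\begin{proof}[Proof of Theorem~\ref{thm:linear}]
It suffices to find, for each $r>0$, a set of $O(n)$ edges that joins every pair at distance at most $r$ by a path of at most six edges and length $O(r)$. We then take the union over $O(1+\log\Phi)$ dyadic values of $r$.
Write $B_\tau$ for the ball of radius $\tau$ around $0$, and let $b=|B_r|$.
If $b\le100$, add all pairs at distance at most $r$. Otherwise, choose $k$ with $b/20<2^k\le b/10$.

We use the following observation. If $2^j\le(|B_\tau|-1)/8$, then a uniformly random linear map $M:X\to\F_2^j$ maps $B_{2\tau}$ onto $\F_2^j$ with probability at least $3/4$.
Indeed, the images of distinct nonzero vectors are uniform and pairwise independent. By Chebyshev's inequality, $M(B_\tau)$ misses any given value with probability at most $1/8$.
So with probability at least $3/4$ it contains more than half of $\F_2^j$, and then every value is a sum of two of its elements.

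\medskip\noindent\emph{Case 1: $|B_{5r}|\le b^2$.}
Take $j=k$ and $\tau=r$.
The expected number of nonzero vectors in $B_{5r}\cap\ker M$ is at most $20b$. Hence some $M$ has at most $40b$ such vectors and also maps $B_{2r}$ onto $\F_2^k$.
Connect each point to a point of $\ker M$ within distance $2r$, and connect all pairs in $\ker M$ within distance $5r$.
Since $|\ker M|\le20n/b$, this uses $O(n)$ edges. Every pair at distance at most $r$ now has a path of at most three edges and length at most $9r$.

\medskip\noindent\emph{Case 2: $|B_{5r}|>b^2$.}
Taking $j=2k$ and $\tau=5r$, we obtain $M=(M_1,M_2)$ that maps $B_{10r}$ onto $\F_2^k\times\F_2^k$.
For $i=1,2$, choose $c_i(x)\in\ker M_i$ such that $x+c_i(x)$ lies in $B_{10r}$ and depends only on $M_ix$.
For each $w\in B_r$, choose $w_1\in B_{10r}$ with $M_1w_1=0$ and $M_2w_1=M_2w$, and let $w_2=w+w_1$. Then $w_i\in B_{11r}\cap\ker M_i$ for both $i$.

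Add the edges $\{x,c_i(x)\}$ for all $x\in X$, and the edges $\{y,y+w_i\}$ for all $y\in\ker M_i$ and $w\in B_r$.
Since $|\ker M_i|\le20n/b$, this uses $O(n)$ edges.
We have $c_i(x+w_i)=c_i(x)+w_i$, so at most three edges lead from any $x$ to $x+w_i$.
Hence at most six edges, each of length at most $11r$, lead from $x$ to $x+w_1+w_2=x+w$.
\end{proof}

\end{document}
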